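\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\DeclareMathOperator{\ric}{ric}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Span}{Span}

\begin{document}
\title{Scalar curvature gives way under weight}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We use the weights attached to a null direction to reduce the problem of prescribing the scalar curvature in indefinite signature to ordinary differential equations and algebraic equations.

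As an application, we show that in dimension at least three every indefinite metric can be given any scalar curvature by a perturbation that preserves the volume density and is arbitrarily small in $C^{0,\alpha}$, for any $\alpha<1$. In particular, on a closed connected manifold of dimension at least three with zero Euler characteristic, every smooth function is the scalar curvature of a Lorentzian metric.
\end{abstract}

\renewcommand{\thefootnote}{\fnsymbol{footnote}}
\footnotetext{\emph{MSC class 2020}: \emph{Primary} 53C50; \emph{Secondary} 53C21 53B30}
\footnotetext{\emph{Keywords}: prescribed scalar curvature, Lorentzian metric, pseudo-Riemannian metric, null coordinates, Kerr--Schild deformation.}
\renewcommand{\thefootnote}{\arabic{footnote}}

This paper is concerned with the question of which functions on a manifold arise as the scalar curvature of a metric. In the Riemannian case, Kazdan and Warner \cite{KW} proved that on a closed connected manifold of dimension at least three every function which is negative somewhere does arise, whereas the other functions meet topological obstructions (see e.g. \cite{GL}). The asymmetry between the two signs is visible at the local level: scalar curvature can be decreased by localized, $C^0$-small perturbations (\cite{Lohkamp}), but its lower bounds survive $C^0$ limits (\cite{Gromov}).

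It is natural to ask what remains of this picture for indefinite metrics, and above all for Lorentzian ones. On a closed Lorentzian surface the scalar curvature integrates to zero, so there are restrictions (see \cite{Burns}). In dimension $n\geq3$ the problem was taken up by Nardmann \cite{Nardmann}. He proved that on a compact manifold every function is realized, in every connected component of the space of metrics of index $q$, provided that $3\leq q\leq n-3$. For index one and two he obtained existence under additional hypotheses. For instance, on a compact connected orientable four-manifold with nonempty boundary, each component of the space of time-orientable Lorentzian metrics realizes every function which is positive somewhere. To our knowledge, these results have not been improved since, and the problem has remained open in Lorentzian signature, in index two, and in dimensions three to five. In particular, it was not known whether a closed manifold with a Lorentzian metric has a scalar-flat one.

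The method of \cite{Nardmann} is to rescale the metric along a timelike distribution and along its orthogonal complement, in such a way that the problem becomes a semilinear elliptic equation. The terms that make this equation solvable come from the nonintegrability of the two distributions. In Lorentzian signature one of them is a line field, hence integrable, and the two signs of the scalar curvature are not on an equal footing.

A different mechanism appears in Conti's construction of Ricci-flat metrics on nilpotent Lie algebras \cite{Conti}. There, the metric is antidiagonal relative to a basis adapted to a filtration. A count of weights then shows that nearly all the terms in the Ricci tensor vanish, whatever the structure constants may be, and the term that is left is dealt with by linear algebra. Since this argument does not see the values of the coefficients, it also applies when they are functions. We apply it to an arbitrary indefinite metric in null coordinates, where the metric is block antidiagonal up to components of weight one and two. The count shows that the scalar curvature is linear in the component of weight two and quadratic in those of weight one, and that all the terms of top weight involve derivatives in a single direction. This allows us to solve the equation exactly, with compact support, and without any elliptic theory. We obtain:

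\begin{theoremA}
Let $(M,g)$ be a pseudo-Riemannian manifold of indefinite signature and dimension $n\geq3$. Let $s$ be a smooth function on $M$, and let $U$ be an open set containing the support of $s-\scal g$. Then there is a smooth metric $g'$ with $\scal g'=s$ which has the same volume density as $g$ and coincides with $g$ outside $U$. For every $\alpha<1$, it can be chosen arbitrarily close to $g$ in the fine $C^{0,\alpha}$ topology.
\end{theoremA}

\begin{theoremB}
Let $M$ be a manifold of dimension $n\geq3$, with or without boundary. Every indefinite metric on $M$ is homotopic to one with any prescribed scalar curvature and any prescribed volume density. In particular, if $M$ is closed and connected, the following are equivalent: $\chi(M)=0$; $M$ has a scalar-flat Lorentzian metric; every smooth function on $M$ is the scalar curvature of a Lorentzian metric.
\end{theoremB}

No compactness is assumed. Theorem~A fails for surfaces, for definite metrics, and for $\alpha=1$ (see Section~\ref{sec:proofs}).

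The proof works on small cells, where after rescaling the metric is nearly flat. In Section~\ref{sec:positive} we show that the component of weight two transports an error in the scalar curvature along null geodesics, and that a component of weight one absorbs it, provided the metric is suitably curved somewhere in the cell. In Section~\ref{sec:opposite} we show that this curvature can be introduced at a negligible cost in scalar curvature.

Several ingredients have precedents. Our weights are the boost weights of \cite{CMPP}, and the linearity in the component of weight two is the classical linearity of Kerr--Schild deformations (\cite{GG,Xanthopoulos}). Integral conditions along null geodesics of the kind we meet occur in characteristic gluing (\cite{ACR}). Compactly supported deformations of the scalar curvature of nonstatic Riemannian metrics are due to Corvino \cite{Corvino}, and the second order obstruction at a flat metric goes back to \cite{FM}. The idea of compensating such obstructions by quadratic terms is used for the Einstein constraint equations in \cite{CR,MOT}. Finally, treating a cover one family of disjoint cells at a time is a device of Nash \cite{Nash}.

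\section{Weights, null coordinates and the scalar curvature}
\label{sec:weights}
In this section we determine how the scalar curvature depends on the components of positive weight. All objects are smooth, repeated indices are summed, and we write $du\,dr$ for $\frac12(du\otimes dr+dr\otimes du)$. We will use the fact that the derivative of the scalar curvature at $g$, in the direction of a trace-free symmetric tensor $h$, is
\begin{equation}
\label{eqn:linearization}
\nabla_a\nabla_bh^{ab}-\ric_{ab}h^{ab};
\end{equation}
see \cite[Theorem 1.174]{Besse}.

We say that $r,u,y^1,\dotsc,y^{n-2}$ are \emph{null coordinates} for a metric $g$ if
\[g(\partial_r,\cdot)=du.\]
Then $\partial_r=\grad u$ is a null gradient, so $\nabla_{\partial_r}\partial_r=0$. Capital indices $A,B$ will range over $1,\dotsc,n-2$ and refer to the coordinates $y^A$. We collect the coordinates other than $r$ in $z=(u,y^1,\dotsc,y^{n-2})$, denote $\partial_r$-derivatives of functions by a prime, and set $\mu=\abs{\det(g_{ab})}^{1/2}$.

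In null coordinates we have $g^{uu}=g^{uA}=0$ and $g^{ur}=1$, the matrix $(g^{AB})$ is the inverse of $(g_{AB})$, and
\begin{equation}
\label{eqn:components}
g_{rr}=g_{rA}=0,\quad g_{ru}=1,\quad g_{uA}=-g_{AB}g^{rB},\quad g_{uu}=-g^{rr}+g_{AB}g^{rA}g^{rB}.
\end{equation}
The functions $g^{rr}$ and $g^{rA}$ can be chosen freely, and they do not affect $\det(g_{ab})=-\det(g_{AB})$. Therefore, given two functions $f$ and $X$, there is a metric $g[f,X]$ whose inverse is
\[g^{-1}+H,\qquad H=f\,\partial_r\otimes\partial_r+X(\partial_r\otimes\partial_1+\partial_1\otimes\partial_r).\]
It has the same signature and the same volume density as $g$.

\begin{lemma}
\label{lemma:weights}
In null coordinates,
\[\scal g[f,X]=\scal g+Pf+DX+Q(X),\]
where $P$ and $D$ are the linear operators defined by $Pf+DX=-\nabla_a\nabla_bH^{ab}+\ric_{ab}H^{ab}$, and $Q(X)$ is a quadratic form in $X,X',X''$ whose coefficients are universal polynomials in $g_{AB}$, $g^{AB}$ and their $\partial_r$-derivatives. Moreover,
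\begin{equation}
\label{eqn:P}
Pf=-\mu^{-1}(\mu f)''+\ric_{rr}f.
\end{equation}
\end{lemma}
\begin{proof}
Give weight $1$ to an upper index $r$ or a lower index $u$, weight $-1$ to a lower index $r$ or an upper index $u$, and weight $0$ to the indices $A$. Thus, the variables
\[g^{rr},\qquad g^{rA},\qquad g_{AB},\ g^{AB}\]
have weights $2$, $1$, $0$ respectively, and the derivatives $\partial_r,\partial_A,\partial_u$ have weights $-1,0,1$. By \eqref{eqn:components}, every component of $g$ or $g^{-1}$ is a polynomial in these variables, homogeneous of the weight indicated by its indices.

In the coordinate formula for the scalar curvature all indices are contracted, and each term contains exactly two derivatives. Hence $\scal g$ is a sum of monomials of total weight zero, each containing two derivatives. The derivatives contribute at least $-2$ to the weight, with equality only if both are $\partial_r$. It follows that a monomial which has degree greater than one in the variables of positive weight contains two factors of the form $g^{rA}$, no factor $g^{rr}$, and no derivative other than $\partial_r$.

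Passing to $g[f,X]$ adds $f$ to $g^{rr}$ and $X$ to $g^{r1}$. The resulting change in the scalar curvature is therefore the sum of a part which is linear in $(f,X)$ and a quadratic form $Q(X)$ as in the statement. The linear part is given by \eqref{eqn:linearization} with $h=-H$, since $H$ is trace-free. Finally, \eqref{eqn:P} holds because $\nabla_{\partial_r}\partial_r=0$ and the divergence of $f\partial_r$ is $\mu^{-1}(\mu f)'$.
\end{proof}

We are interested in solutions with compact support. Suppose that the null coordinates range in $I\times N$, where $r$ belongs to a compact interval $I$ with $0$ in its interior, and $z$ to a closed cube $N$. Let $\zeta_1,\zeta_2$ be the solutions of
\[\zeta''=\ric_{rr}\zeta\]
such that $(\zeta_1,\zeta_1')=(1,0)$ and $(\zeta_2,\zeta_2')=(0,1)$ at $r=0$. We define the \emph{moments} of a function $\varphi$ on $I\times N$ as the functions of $z$
\[m_i(\varphi)=\int_I\zeta_i\varphi\,\mu\,dr,\qquad i=1,2.\]
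We will also need the functions
\begin{equation}
\label{eqn:ab}
a_i=\partial_1\zeta_i'-\Gamma^r_{r1}\zeta_i'-\Gamma^A_{r1}\partial_A\zeta_i-\ric_{r1}\zeta_i,\qquad
b_i^A=\delta_1^A\zeta_i'-\Gamma^A_{r1}\zeta_i,
\end{equation}
where the $\Gamma$'s are the Christoffel symbols of $g$.

\begin{lemma}
\label{lemma:moments}
Let $J$ be a compact interval in the interior of $I$, and $K$ a compact set in the interior of $N$.
\begin{enumerate}
\item If $\varphi$ is supported in $J\times K$ and its moments vanish, then the solution of $Pf=\varphi$ which vanishes to the left of $J$ is supported in $J\times K$.
\item If $X$ is supported in $J\times K$, then
\[m_i(DX)=-2\int_IXa_i\,\mu\,dr+2\,\partial_A\int_IXb_i^A\,\mu\,dr.\]
\end{enumerate}
\end{lemma}
\begin{proof}
Set $F=\mu f$. By \eqref{eqn:P}, we have $(F'\zeta_i-F\zeta_i')'=-\zeta_i\varphi\mu$. If the moments vanish, both Wronskians $F'\zeta_i-F\zeta_i'$ vanish to the right of $J$, and so does $F$. It is clear that $F$ vanishes for $z\notin K$.

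For the second part, let $v$ be a function of $z$. Integrating by parts gives
\[\int v\zeta_i\,DX\,\mu\,dr\,dz=-2\int X\bigl(\nabla^2(v\zeta_i)(\partial_r,\partial_1)-v\zeta_i\ric_{r1}\bigr)\mu\,dr\,dz.\]
Since $\Gamma^u_{r1}=\frac12\partial_1g_{rr}=0$, the expression in parentheses equals $va_i+b_i^A\partial_Av$. The formula follows by one more integration by parts, as $v$ is arbitrary.
\end{proof}

\begin{example}
\label{ex:flat}
Consider the flat metric
\begin{equation}
\label{eqn:eta}
\eta=2\,du\,dr+\sum_A\sigma_A(dy^A)^2,\qquad\sigma_A=\pm1.
\end{equation}
In this case one finds
\[\scal\eta[f,X]=-f''-2\partial_1X'+\tfrac12\sigma_1(X')^2.\]
If $f$ and $X$ have compact support, the integral along a line parallel to $\partial_r$ is $\frac12\sigma_1\int(X')^2dr$. Thus, in Lorentzian signature, perturbations of this type can never produce a negative total scalar curvature out of the flat metric. Notice that the functions $a_i$ are zero here. We will have to curve the metric first, so as to make them independent.
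\end{example}

\section{Metrics from positive weights}
\label{sec:positive}
In this section we show that the perturbations $g[f,X]$ are sufficient to make any small change in the scalar curvature of a nearly flat metric, provided that it is curved in a specific way near one point.

Let $\Omega$ be an open ball centered at the origin of $\R^n$, $n\geq3$, endowed with the metric $\eta$ of \eqref{eqn:eta}. Every indefinite signature can be obtained in this way. We fix a sequence of positive numbers $\varepsilon=\varepsilon_\nu$ tending to zero, and consider sequences of tensors depending on $\nu$. The index $\nu$ will be omitted, and finitely many of its values may be discarded at any step. We write $T=O(\varepsilon^k)$ if $\varepsilon^{-k}T$ is bounded in every $C^m$ norm on compact sets, and $T=o(\varepsilon^k)$ if it tends to zero in all these norms. A sequence is \emph{compactly supported} in an open set if all its terms are supported in one compact subset.

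By a \emph{box} we mean a set $I\times N$ as in Section~\ref{sec:weights}, relative to any system of affine coordinates in which $\eta$ takes the form \eqref{eqn:eta}.

\begin{lemma}
\label{lemma:coordinates}
Let $\mathcal B\subset\Omega$ be a box, and let $g=\eta+o(1)$ be a sequence of metrics on $\Omega$. There are embeddings $\Psi_g\colon\mathcal B\to\Omega$ such that $\Psi_g=\mathrm{id}+o(1)$ and the coordinates of $\mathcal B$ are null for $\Psi_g^*g$. If $\hat g=g+o(\varepsilon)$, then $\Psi_{\hat g}^*\hat g=\Psi_g^*g+o(\varepsilon)$.
\end{lemma}
\begin{proof}
Along $\{r=0\}$, the equation $g^{uu}+2\lambda g^{ur}+\lambda^2g^{rr}=0$ has a simple root $\lambda=o(1)$. Let $k$ be the null vector which is $g$-dual to $du+\lambda\,dr$, and set
\[\Psi_g(r,z)=\exp_{(0,z)}(r\,k(z)).\]
For $g=\eta$ this is the identity. The estimates follow from the smooth dependence of geodesics on the metric and on the initial conditions; in particular, $\Psi_g$ is an embedding for $\nu$ large.

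Relative to $\Psi_g^*g$, the field $\partial_r$ is null and geodesic. If $\partial_j$ is any other coordinate field, the $\partial_r$-derivative of $\langle\partial_r,\partial_j\rangle$ is therefore $\frac12\partial_j\langle\partial_r,\partial_r\rangle=0$, and its value at $r=0$ is $du(\partial_j)$. Hence the coordinates are null.
\end{proof}

Observe that $\Psi_g$ and its inverse preserve the estimates $O(\varepsilon^k)$ and $o(\varepsilon^k)$, as well as the property of being compactly supported in the interior of $\mathcal B$.

The curvature we need is provided by the tensor
\begin{equation}
\label{eqn:hstar}
h_*=-r^2\,du\,dr+2r^{2n}\,du\,dy^1+\sigma_1r^2(dy^1)^2+2\sum_{A\geq2}\sigma_Ar^{2A}\,dy^1dy^A.
\end{equation}
For the rest of this section, we fix a symmetric tensor $h$ on $\Omega$, independent of $\nu$, which coincides with $h_*$ near the origin. We say that a sequence of metrics $g$ on $\Omega$ is \emph{adapted} if
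\[g=\eta+\varepsilon h+o(\varepsilon).\]
We say that an open set $V\subset\Omega$ is \emph{flexible} if, for every adapted $g$ and every sequence of functions $\psi=o(\varepsilon^2)$ compactly supported in $V$, there is a sequence of metrics $g'$ such that:
\begin{enumerate}
\item[(C1)] $g'$ is adapted;
\item[(C2)] $g'-g$ is compactly supported in $\Omega$;
\item[(C3)] $g'$ and $g$ have the same volume density;
\item[(C4)] $\scal g'=\scal g+\psi$.
\end{enumerate}
A union of flexible sets is flexible. Indeed, one can split $\psi$ into finitely many summands by a fixed partition of unity and add them one at a time, thanks to (C1).

\begin{lemma}
\label{lemma:absorb}
The origin has a flexible neighbourhood.
\end{lemma}
\begin{proof}
Let $\mathcal B=I\times N$ be a box around the origin, in the given coordinates, such that $h=h_*$ near $\mathcal B$. We will show that its interior is flexible.

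For the metric $\hat g=\eta+\varepsilon h$, the gradient of $u$ near $\mathcal B$ is the null vector field $(1-\frac12\varepsilon r^2)^{-1}\partial_r$. Hence $\Psi_{\hat g}$ amounts to replacing the coordinate $r$ with $r-\frac16\varepsilon r^3$. Let $g$ be adapted. By Lemma~\ref{lemma:coordinates}, after pulling back by $\Psi_g$ we can assume that the coordinates of $\mathcal B$ are null for $g$ and
\[g=\eta+\varepsilon\Bigl(2r^{2n}\,du\,dy^1+\sigma_1r^2(dy^1)^2+2\sum_{A\geq2}\sigma_Ar^{2A}\,dy^1dy^A\Bigr)+o(\varepsilon).\]
The first order term only depends on $r$. Up to $o(\varepsilon)$, we compute
\[\Gamma^A_{r1}=\varepsilon Ar^{2A-1},\quad\Gamma^r_{r1}=\varepsilon nr^{2n-1},\quad\ric_{r1}=\varepsilon n(2n-1)r^{2n-2},\quad\ric_{rr}=-\varepsilon,\]
and consequently $\zeta_1=1-\frac12\varepsilon r^2$ and $\zeta_2=r-\frac16\varepsilon r^3$, again up to $o(\varepsilon)$. Substituting in \eqref{eqn:ab} gives, up to $o(1)$,
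\begin{equation}
\label{eqn:powers}
\begin{array}{lll}
\varepsilon^{-1}a_1=-n(2n-1)r^{2n-2},&\varepsilon^{-1}a_2=-2n^2r^{2n-1},\\[2pt]
\varepsilon^{-1}b_1^1=-2r,&b_2^1=1,\\[2pt]
\varepsilon^{-1}b_1^A=-Ar^{2A-1},&\varepsilon^{-1}b_2^A=-Ar^{2A},&2\leq A\leq n-2.
\end{array}
\end{equation}
The right hand sides are nonzero multiples of distinct powers of $r$, so they are linearly independent on any interval.

Denote by $F_1,\dotsc,F_{2n-2}$ the left hand sides of \eqref{eqn:powers}, and fix a nonzero function $\omega(r)\geq0$ supported in the interior of $I$. The Gram matrix $\int_IF_kF_l\,\omega\mu\,dr$ is a fixed invertible matrix plus $o(1)$. Therefore, taking linear combinations of the $\omega F_k$ with coefficients depending on $z$, we find functions $p_1,p_2=O(1)$ supported in $\supp\omega\times N$ such that, for all $z$,
\[\int_Ip_ja_i\,\mu\,dr=\varepsilon\delta_{ij},\qquad\int_Ip_jb_i^A\,\mu\,dr=0.\]

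Now let $\psi=o(\varepsilon^2)$ be compactly supported in the interior of $\mathcal B$, and put
\[X=\varepsilon\bigl(c_1(z)p_1+c_2(z)p_2\bigr),\]
where $c=(c_1,c_2)$ has compact support in the interior of $N$ and is to be determined. By Lemma~\ref{lemma:moments}, $m_i(DX)=-2\varepsilon^2c_i$. By Lemma~\ref{lemma:weights}, $Q(X)$ does not involve derivatives of $c$, so $m_i(Q(X))=\varepsilon^2Q_i(z,c)$, where $Q_i$ is a quadratic form in $c$ with coefficients $O(1)$. Thus, the function
\[\varphi=\psi-DX-Q(X)\]
has vanishing moments if and only if $c$ solves the algebraic equations
\[-2c_i+Q_i(z,c)=\varepsilon^{-2}m_i(\psi),\qquad i=1,2.\]
The right hand side is $o(1)$. By the implicit function theorem there is a unique small solution $c(z)$; it is smooth, it is $o(1)$, and it vanishes wherever the moments of $\psi$ do.

With this choice, $X$ and $\varphi$ are $o(\varepsilon)$ and compactly supported in the interior of $\mathcal B$. By Lemma~\ref{lemma:moments}, the linear ordinary differential equation $Pf=\varphi$ has a solution with the same two properties. By Lemma~\ref{lemma:weights}, the metric $g'=g[f,X]$, extended by $g$ outside the box, satisfies (C1)--(C4).
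\end{proof}

The component of weight two can now be used to spread flexibility along null lines.

\begin{lemma}
\label{lemma:transport}
Let $x,x'$ be distinct points of $\Omega$ such that $x'-x$ is null for $\eta$. If $x'$ has a flexible neighbourhood $V$, then so does $x$.
\end{lemma}
\begin{proof}
Choose affine coordinates in which $\eta$ has the form \eqref{eqn:eta}, $x$ is the origin, and $x'$ is the point $r=1$, $z=0$. Choose $0<\delta<\frac12$ and a box $[-\delta,1+\delta]\times N$ in $\Omega$ such that $[1-\delta,1+\delta]\times N$ is contained in $V$. We claim that the interior of $[-\delta,\delta]\times N$ is flexible.

Let $g$ be adapted, and let $\psi=o(\varepsilon^2)$ be compactly supported in this set. In the null coordinates given by Lemma~\ref{lemma:coordinates}, solve $Pf=\psi$ with $f=0$ near $r=-\delta$; then $f=o(\varepsilon^2)$. Let $\chi(r)$ equal one for $r\leq1-\delta/2$ and zero for $r\geq1+\delta/2$. We have
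\[P(\chi f)=\psi+\psi_1,\]
where $\psi_1=o(\varepsilon^2)$ is compactly supported in $V$. By Lemma~\ref{lemma:weights}, the metric $g_1=g[\chi f,0]$ satisfies (C1)--(C3), and its scalar curvature is exactly $\scal g+\psi+\psi_1$. It remains to apply the flexibility of $V$ to $g_1$ and $-\psi_1$.
\end{proof}

\begin{theorem}
\label{thm:flexible}
The ball $\Omega$ is flexible.
\end{theorem}
\begin{proof}
Say that two points are equivalent if they are joined by a chain of null segments in $\Omega$. Since $\eta$ is indefinite, null vectors span $\R^n$, so the equivalence classes are open; hence there is only one. By Lemmas~\ref{lemma:absorb} and~\ref{lemma:transport}, every point has a flexible neighbourhood.
\end{proof}

\section{Metrics from opposite weights}
\label{sec:opposite}
In order to apply Theorem~\ref{thm:flexible} to a nearly flat metric, we must make it adapted by adding a term $\varepsilon h$, and this has to change the scalar curvature by no more than $o(\varepsilon^2)$. In this section we show that $h$ can be chosen accordingly. The obstruction is quadratic in $h$, and we will see that tensors with components of two opposite weights contribute to it with either sign.

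Given a metric $g$ and a small symmetric tensor $h$, set
\[g\ast h=\abs{\frac{\det g}{\det(g+h)}}^{1/n}(g+h).\]
This is a metric with the same volume density as $g$, and it equals $g$ wherever $h$ vanishes. From now on, indices are raised and traces are taken using $\eta$. For a trace-free $h$, we have an expansion
\[\scal(\eta\ast th)=t\,Lh+t^2q(h)+\dotsb,\qquad Lh=\partial_a\partial_bh^{ab}.\]
Here $q$ is a quadratic differential operator with constant coefficients, each of whose terms contains two derivatives.

If $h$ is trace-free with compact support, then
\begin{equation}
\label{eqn:secondvariation}
\int q(h)\,dx=\int\Bigl(-\frac14\partial_ch_{ab}\,\partial^ch^{ab}+\frac12\partial_ah^{ab}\,\partial^ch_{cb}\Bigr)dx.
\end{equation}
Indeed, since the volume density is constant along the path, the left hand side is half the second variation of the total scalar curvature at its critical point $\eta$. This equals $-\frac12\int\dot\ric_{ab}h^{ab}dx$, where the linearized Ricci tensor is given by $2\dot\ric_{ab}=\partial_a\partial^ch_{cb}+\partial_b\partial^ch_{ca}-\partial^c\partial_ch_{ab}$.

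Let $Z$ be the space of functions
\[Z=\Span\{1,\ x^1,\dotsc,x^n,\ \eta_{ab}x^ax^b\},\]
where the $x^a$ are linear coordinates. The Hessian of an element of $Z$ is a multiple of $\eta$. Therefore $Lh$ is $L^2$-orthogonal to $Z$ whenever $h$ is trace-free with compact support. We will need the converse, which is well known; we include the short proof.

\begin{lemma}
\label{lemma:cokernel}
Let $V\subset\R^n$ be open and connected, and let $\varphi\in C_c^\infty(V)$ be orthogonal to $Z$. Then $\varphi=Lh$ for some trace-free symmetric tensor $h$ with compact support in $V$.
\end{lemma}
\begin{proof}
Recall that an element of $C_c^\infty(V)$ with zero integral is the divergence of a vector field with compact support in $V$. Thus, $\varphi=\partial_a\varphi^a$. Since $\int\varphi^a=-\int x^a\varphi=0$, we can repeat the argument and write $\varphi=\partial_a\partial_b\varphi^{ab}$, where we may assume that $\varphi^{ab}$ is symmetric. Its trace $\tau$ satisfies $2\int\tau=\int\eta_{ab}x^ax^b\varphi=0$, so $\tau=\partial_a\tau^a$. The tensor
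\[h^{ab}=\varphi^{ab}-\frac\tau n\eta^{ab}+\frac1{2(n-1)}\Bigl(\partial^a\tau^b+\partial^b\tau^a-\frac{2\tau}n\eta^{ab}\Bigr)\]
is trace-free and satisfies $Lh=\varphi$.
\end{proof}

\begin{lemma}
\label{lemma:signs}
There are trace-free symmetric tensors $h^+,h^-$ with compact support in $\R^n$ such that $Lh^\pm=0$ and $\int q(h^\pm)\,dx=\pm1$.
\end{lemma}
\begin{proof}
Fix a constant trace-free symmetric tensor $T$ with $T^{11}=1$, where the index $1$ refers to $y^1$. For $\kappa=\pm1$, the tensor
\[S=\partial_r\otimes\partial_r+\kappa\,\partial_u\otimes\partial_u\]
is trace-free, and $S_{ab}S^{ab}=2\kappa$. For any function $\phi$, the tensor
\[h=(T^{ab}\partial_a\partial_b\phi)\,S-(S^{ab}\partial_a\partial_b\phi)\,T\]
is trace-free and satisfies $Lh=0$. Take $\phi=\chi\cos(\lambda y^1)$, where $\chi\neq0$ has compact support and $\lambda$ is large. The leading term of $h$ is $-\lambda^2\chi\cos(\lambda y^1)S$. Since $S(dy^1,\cdot)=0$, the divergence of $h$ grows at most like $\lambda^2$. Hence \eqref{eqn:secondvariation} gives
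\[\lim_{\lambda\to\infty}\lambda^{-6}\int q(h)\,dx=-\frac{\kappa\sigma_1}4\int\chi^2dx.\]
Both signs occur, and it suffices to multiply by a constant.
\end{proof}

\begin{proposition}
\label{prop:model}
There are trace-free symmetric tensors $h,h_2$ with compact support in $\Omega$ such that $h=h_*$ near the origin and
\[Lh=0,\qquad Lh_2+q(h)=0.\]
\end{proposition}
\begin{proof}
The tensor $h_*$ of \eqref{eqn:hstar} is trace-free. It only depends on $r$, and $h_*^{rr}=(h_*)_{uu}=0$, so $Lh_*=0$. Let $\chi$ be a cutoff function equal to one near the origin, such that $d\chi$ is supported in an open spherical shell $V$ around the origin whose closure lies in $\Omega\setminus\{0\}$. Then $L(\chi h_*)$ is supported in $V$ and orthogonal to $Z$. Applying Lemma~\ref{lemma:cokernel} on $V$ and subtracting, we obtain a trace-free tensor $h_0$ with compact support in $\Omega$ such that $h_0=h_*$ near the origin and $Lh_0=0$.

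For any trace-free tensor $k$ with compact support, let $\theta(k)\in Z^*$ be the functional $\zeta\mapsto\int\zeta\,q(k)\,dx$. For $p\in\R^n$ and $\delta>0$, set
\[h^\pm_{p,\delta}(x)=\delta^{(2-n)/2}\,h^\pm\bigl((x-p)/\delta\bigr),\]
with $h^\pm$ as in Lemma~\ref{lemma:signs}. These tensors lie in the kernel of $L$, and as $\delta\to0$ the functional $\theta(h^\pm_{p,\delta})$ tends to $\pm$ the evaluation at $p$.

Since $Z$ consists of polynomials, we can choose $n+2$ points in $\Omega\setminus\supp h_0$ whose evaluations form a basis of $Z^*$. Placing one tensor of each sign near each of these points, we obtain $k_1,\dotsc,k_{2n+4}$ in the kernel of $L$, with supports in $\Omega$ that are disjoint from each other and from $\supp h_0$, such that the $\theta(k_j)$ are as close as we wish to the basis elements and their opposites. If they are close enough, their linear combinations with nonnegative coefficients fill $Z^*$. Thus, we can write
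\[-\theta(h_0)=\sum_jt_j^2\,\theta(k_j).\]
Set $h=h_0+\sum_jt_jk_j$. The supports being disjoint, we have $\theta(h)=0$; in other words, $q(h)$ is orthogonal to $Z$. Lemma~\ref{lemma:cokernel} provides $h_2$.
\end{proof}

We can now remove the assumption that the metric is adapted.

\begin{theorem}
\label{thm:local}
Let $g=\eta+o(\varepsilon)$ be a sequence of metrics on $\Omega$, and let $\psi=o(\varepsilon^2)$ be compactly supported in $\Omega$. Then there is a sequence of metrics $g'=g+O(\varepsilon)$ satisfying (C2)--(C4).
\end{theorem}
\begin{proof}
Let $h,h_2$ be as in Proposition~\ref{prop:model}, and use this $h$ in the definition of adapted sequences. The sequence
\[g_1=g\ast(\varepsilon h+\varepsilon^2h_2)\]
is adapted, because $h$ is trace-free, and it satisfies (C2) and (C3).

The difference $\scal(g\ast k)-\scal g$ is a smooth function of the $2$-jets of $g$ and $k$, and it vanishes for $k=0$. In its Taylor expansion with respect to $k$, the coefficients differ by $o(\varepsilon)$ from their values at $g=\eta$. Therefore,
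\[\scal g_1-\scal g=\varepsilon\,Lh+\varepsilon^2\bigl(Lh_2+q(h)\bigr)+o(\varepsilon^2)=o(\varepsilon^2).\]
This function is compactly supported in $\Omega$. We conclude by applying Theorem~\ref{thm:flexible} to $g_1$ and $\psi-(\scal g_1-\scal g)$.
\end{proof}

\section{Proofs of Theorems A and B}
\label{sec:proofs}
In this section we pass from Theorem~\ref{thm:local} to arbitrary metrics and arbitrary functions by rescaling. We first work in a chart.

\begin{proposition}
\label{prop:chart}
Let $g$ be an indefinite metric on a connected open set $V\subset\R^n$, $n\geq3$. Let $\psi\in C^\infty_c(V)$ and $0<\alpha<1$. Then there are metrics $g'$ with the same volume density as $g$ such that $\scal g'=\scal g+\psi$ and $g'-g$ has compact support in $V$ and arbitrarily small $C^{0,\alpha}$ norm.
\end{proposition}
\begin{proof}
Let $\eta$ be the metric \eqref{eqn:eta} with the signature of $g$. For every $x$ in a compact neighbourhood $K\subset V$ of $\supp\psi$, choose a linear map $\Lambda_x$ such that $g_x(\Lambda_x\cdot,\Lambda_x\cdot)=\eta$, in such a way that $\Lambda_x$ and $\Lambda_x^{-1}$ are uniformly bounded. Fix a function $\chi\in C_c^\infty((-1,1)^n)$ whose translates by $\Z^n$ add up to one.

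Let $\ell$ range over the reciprocals of large integers. For $m\in\Z^n$, set
\[\psi_m(x)=\psi(x)\chi(x/\ell-m),\qquad\Phi_m(v)=\ell m+\ell\Lambda_{\ell m}v.\]
We only consider the finitely many $m$ for which $\psi_m\neq0$; for these, $\ell m$ lies in $K$. There is a ball $\Omega$, independent of $\ell$ and $m$, such that all the functions $\Phi_m^*\psi_m$ are supported in one compact subset of $\Omega$. For $\ell$ small, the cells $\Phi_m(\overline\Omega)$ are contained in $K$. Moreover, there is an integer $d$, independent of $\ell$, such that the cells corresponding to distinct elements of a coset of $d\Z^n$ are disjoint. Number the cosets from $1$ to $J=d^n$, choose exponents
\[1=\alpha_0>\alpha_1>\dots>\alpha_J>\alpha,\]
and put $\varepsilon_j=\ell^{\alpha_j}$.

We construct inductively, for $\ell$ small, metrics $g_0=g,g_1,\dotsc,g_J$ which coincide with $g$ outside $K$ and have the same volume density, such that $\scal g_j-\scal g_{j-1}$ is the sum of the $\psi_m$ over the $j$-th coset, and
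\begin{equation}
\label{eqn:induction}
\abs{\partial^\beta(g_j-g)}\leq C_\beta\,\varepsilon_j\,\ell^{-\abs\beta}
\end{equation}
for every multi-index $\beta$, with constants independent of $\ell$.

Suppose that $g_{j-1}$ has been constructed. Arrange the pairs $(\ell,m)$, with $m$ in the $j$-th coset, in a sequence along which $\ell$ tends to zero, and take $\varepsilon=\varepsilon_j$. (If there are only finitely many such pairs, we can take $g_j=g_{j-1}$.) By the choice of $\Lambda_x$ and \eqref{eqn:induction}, on $\Omega$ we have
\[\ell^{-2}\Phi_m^*g_{j-1}=\eta+O(\varepsilon_{j-1})=\eta+o(\varepsilon),\qquad\ell^2\Phi_m^*\psi_m=O(\ell^2)=o(\varepsilon^2).\]
Theorem~\ref{thm:local} applies to these data for all but finitely many pairs, hence for all $m$ when $\ell$ is small. We transfer the resulting metrics back to the cells, which are disjoint, multiply them by $\ell^2$, and extend by $g_{j-1}$. Since multiplying a metric by $\ell^2$ divides its scalar curvature by $\ell^2$, this defines a metric $g_j$ with the required properties.

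The metric $g'=g_J$ has scalar curvature $\scal g+\psi$. Interpolating between the cases $\abs\beta=0,1$ of \eqref{eqn:induction}, we see that the $C^{0,\alpha}$ norm of $g'-g$ is bounded by a constant times $\ell^{\alpha_J-\alpha}$, which tends to zero.
\end{proof}

Recall that a basic neighbourhood of $g$ in the fine $C^{0,\alpha}$ topology is defined by imposing a positive bound on the $C^{0,\alpha}$ norm of $g'-g$ over each member of a locally finite family of compact coordinate balls.

\begin{proof}[Proof of Theorem A]
Fix such a neighbourhood. Since the support of $s-\scal g$ is closed and contained in $U$, we can write $s-\scal g=\sum_{j\geq1}\psi_j$, where $\psi_j\in C_c^\infty(V_j)$ and the $V_j\subset U$ are relatively compact, connected coordinate domains forming a locally finite family in $M$. Starting from $g$, apply Proposition~\ref{prop:chart} successively to $\psi_1,\psi_2,\dotsc$. Each $V_j$ meets finitely many of the balls defining the neighbourhood, so we can arrange that on every ball the $j$-th modification is smaller than $2^{-j-1}$ times the assigned bound. The resulting sequence of metrics is eventually constant on every compact set, and its limit $g'$ has all the required properties.
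\end{proof}

\begin{proof}[Proof of Theorem B]
Any indefinite metric is homotopic, through conformal rescalings, to a metric $g$ with the prescribed volume density. If $M$ has a boundary, extend $g$ and the prescribed function $s$ to a slightly larger manifold without boundary. Theorem~A gives a metric $g'$ with scalar curvature $s$ and the same density, so close to $g$ that the segment between them consists of nondegenerate tensors. Hence $g'$ is homotopic to $g$. The last claim follows because a closed connected manifold has a Lorentzian metric if and only if its Euler characteristic is zero.
\end{proof}

We conclude with the limits of Theorem~A and two consequences. The dimension cannot be lowered, since the total scalar curvature of a closed Lorentzian surface vanishes. The signature must be indefinite, since tori have no Riemannian metric of positive scalar curvature (\cite{GL}). Finally, the exponent cannot be raised to $\alpha=1$. Indeed, on smooth tensors $C^{0,1}$ convergence is $C^1$ convergence, and the coordinate expression of the scalar curvature is the sum of a divergence and a quadratic expression in the first derivatives of the metric. Thus, convergence of metrics in $C^1$ implies convergence of their scalar curvatures as distributions.

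\begin{example}
A Riemannian metric on $\R^n$ which is scalar-flat and Euclidean outside a compact set is flat, as one sees by transplanting it to a torus. In indefinite signature this fails for every $n\geq3$. Let $\chi$ be a cutoff function equal to one near the origin, and consider
\[g=\eta+\chi\,(y^1)^2du^2.\]
Near the origin $g$ is not flat, as $\ric_{uu}=-\sigma_1$, but it is scalar-flat by Example~\ref{ex:flat}. Applying Theorem~A with $s=0$ and with $U$ a spherical shell containing the support of $d\chi$, we obtain a scalar-flat metric which is not flat and equals $\eta$ outside a ball.
\end{example}

\begin{example}
The globally hyperbolic metrics on a manifold form an open set in the fine $C^0$ topology (see \cite{BNM}). By Theorem~A, every globally hyperbolic metric in dimension at least three is therefore a limit, in the fine $C^{0,\alpha}$ topology, of globally hyperbolic metrics with the same volume density and any given scalar curvature. In particular, the $C^0$ stability of lower scalar curvature bounds proved in \cite{Gromov} has no Lorentzian counterpart, either for lower or for upper bounds, even among globally hyperbolic metrics.
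\end{example}

\end{document}
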